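\documentclass[11pt,a4paper]{article}
\usepackage{fullpage,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}

\begin{document}
\title{On Limited Independence and the Optimality of Rosser's Sieve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sieve bounds the probability that some bits, indexed by primes, all vanish, when only certain small sets of the bits are known to be independent. In dimension $\ka\le1$ the best known bounds are those of the Rosser--Iwaniec sieve. Parity examples show that they cannot be improved when $\ka=\frac12$ or $\ka=1$. Are they optimal in the other dimensions below $1$?

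We show that the answer depends on $\ka$. For every $0<\ka\le\frac23$, both the upper and the lower bound are optimal. This determines the extremal sieve functions in these dimensions, and the sifting limit for $\frac12<\ka\le\frac23$.

In contrast, neither bound is optimal if $\frac12<\ka<1$ and Rosser's parameter $\beta$ is less than $4-2/\ka$. The true sifting limit is then smaller than $\beta$. This happens for all $\ka<1$ close enough to $1$.

By duality, both results are statements about distributions with limited independence, and we prove them in that form.
\end{abstract}

\section{Introduction}

Let $n$ be a random term of an integer sequence, and for each prime $p<z$ let the bit $X_p$ record whether $p$ divides $n$. Write $g(p)$ for the probability that $X_p=1$. Fully independent bits would all vanish with probability $V(z)=\prod_{p<z}(1-g(p))$. In practice, independence is known only for sets of primes whose product is at most $z^s$. How far from $V(z)$ can the probability then be?

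The answer depends on $s$ and on the dimension $\ka$, which is the average of $pg(p)$. The sieve of Rosser and Iwaniec \cite{Iw80}, also called the $\beta$-sieve \cite{FI}, places the probability asymptotically between $f(s)V(z)$ and $F(s)V(z)$ for certain explicit functions $f$ and $F$. The lower bound is positive once $s$ exceeds a number $\beta=\beta(\ka)$. For example, $\beta=2$ when $\ka=1$. In that case Selberg showed that both bounds are attained, by the integers with an even or an odd number of prime factors. A similar example works for $\ka=\frac12$ (see \cite{Iw76}, \cite{Se}).

For $\ka>1$ there are better sieves (\cite{Se}, \cite{DHG}, \cite{Fr}, \cite{Br}). For $\ka<1$ the bounds of \cite{Iw80} have remained the best available, and whether they are optimal is an old question. To our knowledge, the extremal functions had been determined only for $\ka=\frac12$ and $\ka=1$. The sifting limit, which is the threshold in $s$ for a positive lower bound, was known only for $\ka\le\frac12$ and $\ka=1$.

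We prove that Rosser's sieve is optimal for all $\ka\le\frac23$ (theorem \ref{opt}), and that it is not optimal on an interval $\ka_1<\ka<1$ (theorem \ref{nonopt}). Thus $\ka=1$ is an isolated case of optimality. Our criterion for failure is $\beta<4-2/\ka$. According to the tabulated values of $\beta$ \cite[Ch.~11]{FI}, this starts to hold between $\ka=0.8$ and $\ka=0.85$; the proofs do not use the tables. We do not decide the dimensions between $\frac23$ and that point, and we do not estimate the size of the improvement.

Our point of view comes from the work of Benjamini, Gurel-Gurevich and Peled \cite{BGP} on $k$-wise independent bits. They identify the extreme probabilities of an event with the values of the best sandwiching polynomials, and then work on whichever side is more convenient. Sieve weights are sandwiching polynomials for the event that all bits vanish, with a weighted notion of degree. In this setting the duality goes back to Selberg (see \cite{Se}, \cite{HB}). We work on the side of distributions throughout.

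In section \ref{opt_sec} we prescribe the probabilities of a family of events, solve for the atoms, and prove that they are nonnegative. The same plan is used in \cite{BGP} for the AND function with small marginals. Replacing primes by their logarithmic sizes is standard (see \cite{Se}, \cite{FM}). The new ingredient is a singular term whose position depends on the two smallest prime factors.

In section \ref{nonopt_sec} we show that a distribution attaining Rosser's bound is very rigid on integers with many nearly equal prime factors. We then find an inequality which such a distribution would violate. This inequality is tight for Selberg's example. Brady \cite{Br} used other inequalities with that property to improve sieves of dimension slightly above $1$.

\section{Basic definitions and properties}

Fix $\ka>0$ and a multiplicative function $g$ with $0\le g(p)<1$ which has \emph{dimension} $\ka$, meaning that
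\begin{equation}\label{dim}
\frac{V(w)}{V(z)}=\Big(\frac{\log z}{\log w}\Big)^{\ka}\Big(1+O\Big(\frac1{\log w}\Big)\Big)\qquad(2\le w\le z).
\end{equation}
One example is $g(p)=\ka/(p+\ka)$. The \emph{size} of a prime $p$ is $\log p/\log z$. Fix $\eps>0$ and let $z\to\infty$. By \eqref{dim}, $\max_{p\ge z^\eps}g(p)\to0$, and the masses $g(p)$, placed at the sizes of the primes, converge weakly on $[\eps,1]$ to
\[
d\mu(t)=\ka\,dt/t .
\]
Write $P(z)=\prod_{p<z}p$ and $X_d=\prod_{p\mid d}X_p$.

\begin{definition}
Let $\A(z,s)$ be the set of distributions $\Q$ of bits $(X_p)_{p<z}$ such that $\Q(X_d=1)=g(d)$ for every $d\mid P(z)$ with $d\le z^s$. Let $M(z,s)$ and $m(z,s)$ be the maximum and minimum of $\Q(\text{all bits are }0)$ over $\A(z,s)$. The \emph{sifting limit} is
\[
\beta^*=\inf\{s:\ \liminf_{z\to\infty}m(z,s)/V(z)>0\}.
\]
\end{definition}

The following is the only result we take from sieve theory.

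\begin{theorem}[Rosser, Iwaniec; see \cite{Iw80} and {\cite[Ch.~11]{FI}}]\label{RI}
There are constants $\beta\ge1$, $A>0$, $B\ge0$, depending on $\ka$, with the following properties. Put $\alpha=\beta-1$. Let $F$ on $(\alpha,\infty)$ and $f$ on $(\beta,\infty)$ be the continuous solutions of
\begin{align*}
s^\ka F(s)&=A\quad(s\le\beta+1),&(s^\ka F(s))'&=\ka s^{\ka-1}f(s-1)\quad(s>\beta+1),\\
\beta^\ka f(\beta+)&=B,&(s^\ka f(s))'&=\ka s^{\ka-1}F(s-1)\quad(s>\beta).
\end{align*}
Then $F(s)$ and $f(s)$ are $1+O(e^{-s})$ as $s\to\infty$, and as $z\to\infty$,
\[
M(z,s)\le(F(s)+o(1))V(z),\qquad m(z,s)\ge(f(s)-o(1))V(z),
\]
uniformly for $s$ in the respective domains, bounded away from $0$ and $\infty$.

If $\ka\le\frac12$ then $\beta=1$. If $\ka\ge\frac12$ then $B=0$. If $\ka>\frac12$ then $\alpha>0$. For $\frac12<\ka<1$, $\alpha$ is the zero of the increasing function
\begin{equation}\label{psi}
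\psi(s)=\int_0^\infty\frac{1-h_s(y)}{y^{2\ka}}\,dy,\qquad h_s(y)=\exp\Big(-sy+\ka\int_0^y\frac{1-e^{-t}}t\,dt\Big).
\end{equation}
\end{theorem}

Here $\psi$ is a positive multiple of the adjoint function which defines $\beta$ in these references. The upper bound for small $s$ follows from the case $s=\beta+1$ and \eqref{dim}, by ignoring the largest primes.

We extend $F$ and $f$ by zero to the whole real line and write $F^+=F$, $F^-=f$.

\section{General tools}

\subsection{Duality -- Sieve weights as sandwiching polynomials}

For real numbers $\lambda_d$, indexed by $d\mid P(z)$ with $d\le z^s$, put $\Lambda=\sum_d\lambda_dX_d$. Let $\one_0$ be the indicator that all bits vanish. Linear programming duality gives the following, exactly as in \cite{BGP}.

\begin{proposition}\label{dual}
$\displaystyle M(z,s)=\min_{\Lambda\ge\one_0}\sum_d\lambda_dg(d)$ \ and \ $\displaystyle m(z,s)=\max_{\Lambda\le\one_0}\sum_d\lambda_dg(d)$.
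\end{proposition}

So $M$ and $m$ are the best main terms that any sieve of level $z^s$ can have.

\subsection{Sets of sizes}

For a finite set $e$ of positive reals, let $T(e)$ be the sum of its elements. We integrate over the finite subsets of an interval $I$ by the rule
\[
\int_{e\subset I}h(e)=\sum_{j\ge0}\frac1{j!}\int_{I^j}h(\{t_1,\dots,t_j\})\,d\mu(t_1)\cdots d\mu(t_j).
\]
In all our uses $I$ is bounded away from $0$ and $h(e)=0$ for large $T(e)$, so the sum is finite.

Let $C(v)$ be the measure of the sets $e\subset(1,\infty)$ with $T(e)\le v$ and $|e|$ even. Define $H(v)$ in the same way with $|e|$ odd. Both vanish for $v<0$, and $C=1$, $H=0$ on $[0,1]$. Weighting each set by the sum of its elements gives
\begin{equation}\label{CH}
vC'(v)=\ka H(v-1),\qquad vH'(v)=\ka C(v-1)\qquad(v>1).
\end{equation}
Since $\mu$ is invariant under scaling, the map $e\mapsto T(e)/t$ carries the even and the odd subsets of $(t,\infty)$ to the measures $dC$ and $dH$, for every $t>0$.

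Put $G=C+H$, $\tilde G=C-H$ and $\omega=2\ka\log2$. The next lemma is proved in the appendix.

\begin{lemma}\label{growth}
Let $\ka<1$. Then $\tilde G$ is positive and nonincreasing on $[0,\infty)$, and for $v>1$,
\[
\frac{\ka}{v+\omega}\le\frac{G'(v)}{G(v)}\le\frac\ka v,\qquad \frac{H'(v)}{H(v)}\ge\frac\ka{v+\omega}.
\]
In particular $G(v)\asymp v^\ka$ for $v\ge1$.
\end{lemma}

\subsection{Buchstab's identity and its defect}

For a sign $\sigma$ let $\phi^\sigma(u,t)=t^{-\ka}F^\sigma(u/t)$. The equations of theorem \ref{RI} say that $-t\,\partial_t\phi^\sigma(u,t)=\ka\phi^{-\sigma}(u-t,t)$, apart from one jump. We record this jump, together with a parameter $\theta$, by
\[
(\sigma_0,a,A_0,\theta)=\begin{cases}(-,\ 1,\ B,\ 1)&\ka\le\frac12,\\[2pt] \big(+,\ \alpha,\ A,\ \frac{\ka}{2\ka-1}\big)&\ka>\frac12,\end{cases}
\qquad c=A_0a^{1-\ka}.
\]
Then for $0<t_1<t_2\le\infty$,
\begin{equation}\label{buch}
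\phi^\sigma(u,t_1)=\phi^\sigma(u,t_2)+\int_{t_1}^{t_2}\phi^{-\sigma}(u-t,t)\,d\mu(t)+\one_{\sigma=\sigma_0}\,J(u;t_1,t_2),
\end{equation}
where the \emph{defect} is
\[
J(u;t_1,t_2)=A_0u^{-\ka}\one_{at_1<u\le at_2}=c\int_{t_1}^{t_2}t^{-\ka}\delta_0(u-at)\,dt .
\]
Here $\delta_0$ is the Dirac mass, and formulas containing it are identities between measures in $u$. We have $\phi^\sigma(u,\infty)=0$, except that $\phi^+(u,\infty)=Au^{-\ka}\one_{u>0}$ when $\ka\le\frac12$.

Both main theorems depend on the alternating sums
\[
N^\sigma(u)=\int_{e\subset(1,\infty)}(-1)^{|e|}\,\phi^{(-1)^{|e|}\sigma}(u-T(e),1).
\]
For $\Gamma\in\{C,H,G,\tilde G\}$ put $Y_\Gamma(v)=\int_{[0,v]}(y+a)^{\ka-1}d\Gamma(y)$, including any atom at $0$.

\begin{lemma}\label{alt}
For $u>0$ and $v=u-a\ne0$,
\[
N^{\sigma_0}(u)=cu^{-\ka}Y_C(v),\qquad N^{-\sigma_0}(u)=\phi^{-\sigma_0}(u,\infty)-cu^{-\ka}Y_H(v).
\]
\end{lemma}
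\begin{proof}
Apply \eqref{buch} to the integrand with $t_1=1$ and $t_2=\min e$, taking $t_2=\infty$ for $e=\emptyset$. The integral term for $|e|=j$ cancels the first term for $|e|=j+1$. There remain $\phi^\sigma(u,\infty)$ and the defects.

If $\sigma=\sigma_0$, the defects come from the even sets $e\subset(t,\infty)$. They add up to
\[
c\int dC(y)\int_1^\infty t^{-\ka}\delta_0(u-yt-at)\,dt=cu^{-\ka}Y_C(v).
\]
If $\sigma=-\sigma_0$, they come from the odd sets and carry a minus sign.
\end{proof}

The particular values of $\beta$ and $B$ enter our construction through the next lemma.

\begin{lemma}\label{limit}
If $\ka\le\frac12$, then $BY_G(v)\le A$ for all $v$. If $\frac12<\ka<1$, then
\[
Y_G(v)-\theta(v+\alpha)^{\ka-1}G(v)\to0\qquad(v\to\infty).
\]
\end{lemma}
\begin{proof}
The function $E=F-f$ is integrable and decays exponentially. From the definition of $N^\pm$,
\[
N^+(u)-N^-(u)=\int E(u-y)\,dG(y).
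\]
The range $y\le u/2$ contributes an exponentially small amount. For $u/2<y\le u$, \eqref{CH} and lemma \ref{growth} give
\[
G'(y)=\frac{\ka G(y-1)}y=\frac{\ka G(v)}u\Big(1+O\Big(\frac{1+u-y}u\Big)\Big).
\]
Hence
\begin{equation}\label{conv}
N^+(u)-N^-(u)=\frac{\ka G(v)}u\int E+O(u^{\ka-2}).
\end{equation}

For $\ka<\frac12$, lemma \ref{alt} turns this into $A-BY_G(v)=O(u^{2\ka-1})\to0$. The claim follows because $Y_G$ is nondecreasing. For $\ka=\frac12$ it is trivial, since $B=0$.

For $\ka>\frac12$ we have $sE'(s)+\ka E(s)+\ka E(s-1)=0$ for almost all $s>\alpha$. Integration gives $(2\ka-1)\int E=\alpha E(\alpha+)=c$, that is, $\ka\int E=\theta c$. The left side of \eqref{conv} equals $cu^{-\ka}Y_G(v)$, and multiplying by $u^\ka/c$ finishes the proof.
\end{proof}

\section{Sieves of dimension less than one}

\subsection{Dimensions up to $2/3$}\label{opt_sec}

\begin{theorem}\label{opt}
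Let $0<\ka\le\frac23$. For every $g$ of dimension $\ka$ and every $s>1$,
\[
\lim_{z\to\infty}\frac{M(z,s)}{V(z)}=F(s),\qquad\lim_{z\to\infty}\frac{m(z,s)}{V(z)}=f(s).
\]
In particular, $\beta^*=\beta$ for $\frac12<\ka\le\frac23$.
\end{theorem}

The bound $\frac23$ is used only in the following lemma, whose proof is in the appendix.

\begin{lemma}\label{ineq}
Let $\frac12<\ka\le\frac23$. Then $\alpha\theta<1$, and for $v\ge0$ and $u=v+\alpha$,
\[
u^{-\ka}Y_C(v)\ge\frac{\theta\,C(v)}{u+1-\alpha\theta},\qquad u^{-\ka}Y_H(v)\le\frac{\theta\,H(v)}{u+1}.
\]
\end{lemma}

\begin{proof}[Proof of theorem \ref{opt}]
Take $\sigma=+$ for the maximum and $\sigma=-$ for the minimum. We build a measure on sets of sizes, and pass to primes at the end. Note that $a\le1$.

\medskip\noindent\emph{Step 1: the construction.}
Fix a level $U>1$. A finite set $d$ has \emph{type} $\sigma(d)=(-1)^{|d|}\sigma$ and \emph{remaining level} $u(d)=U-T(d)$. For $0<r\le r'$ put
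\[
b(r,r')=a\big(\theta r^{1-\ka}-(\theta-1)r'^{\,1-\ka}\big)_+^{1/(1-\ka)},
\]
so that $0\le b(r,r')\le ar$. Let $d$ be nonempty, with smallest element $r$ and second smallest element $r'$. Define
\begin{equation}\label{R}
R_U(d)=\phi^{\sigma(d)}(u(d),r)+\one_{\{|d|\ge2,\ \sigma(d)=-\sigma_0\}}\,\frac{\theta c}{\ka}\,r^{1-\ka}\,\delta_0\big(u(d)+r-b(r,r')\big).
\end{equation}
This will be the density of the event that a sample contains $d$ and has no smaller element. Inclusion--exclusion then dictates the density of the sample itself:
\begin{equation}\label{q}
q_U(x)=\int_{e\subset(\min x,\infty)}(-1)^{|e|}R_U(x\cup e).
\end{equation}

Fix $0<2\eps<\delta<1$. Let $R$ and $q$ be the averages of $R_U$ and $q_U$ over $U\in[s+\delta,s+2\delta]$. We use $q(x)$ for $\eps\le\min x\le1$, and put $q(x)=0$ for all other nonempty $x$. We let $q(\emptyset)$ be the average of $F^\sigma(U)$. The averaging makes $q$ a bounded function, locally uniformly in $\eps$, and $q(x)=0$ when $T(x)>s+3$.

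\medskip\noindent\emph{Step 2: $q$ is nonnegative.}
The expression \eqref{q} is homogeneous under scaling of $U$ and $x$, so we may assume $\min x=1$. Let $r'$ be the next element of $x$, or $\infty$ if there is none. Write $u=u(x)$ and $v=u-a$.

The first term of \eqref{R} contributes $N^{\sigma(x)}(u)$. The contribution of the second term for $e=\emptyset$ is nonnegative. For $e\ne\emptyset$, let $t=\min e$ and write $T(e)=t+yt$. The argument of $\delta_0$ is then $u-yt-\tau(t)$, where
\[
\tau(t)=t-1+b(1,\min(t,r')),\qquad\tau(1)=a.
\]
Put $\ell(t)=t\tau'(t)-\tau(t)$.

If $\ka\le\frac12$, then $\tau(t)=t$ and $\ell=0$. If $\ka>\frac12$, the function $b(t)=b(1,t)$ is nonincreasing and satisfies
\[
b(t)-tb'(t)=\alpha\theta\,\big(b(t)/\alpha\big)^{\ka}\in[0,\alpha\theta]\qquad(t\ge1).
\]
So in this case $\tau'\ge1-\alpha\theta>0$ and $1-\alpha\theta\le\ell\le1$.

In both cases the equation $yt+\tau(t)=u$ has a root $t\ge1$ exactly when $y\le v$. The root is unique, and there $t(y+\tau'(t))=u+\ell(t)$. Therefore the second term of \eqref{R}, integrated over nonempty $e$, contributes
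\[
-\theta c\int_{[0,v]}\frac{dC(y)}{u+\ell}\quad\text{if }\sigma(x)=\sigma_0,\qquad\qquad
\theta c\int_{[0,v]}\frac{dH(y)}{u+\ell}\quad\text{if }\sigma(x)=-\sigma_0,
\]
where $\ell$ is evaluated at the root.

We add this to the value of $N^{\sigma(x)}(u)$ from lemma \ref{alt}. Both vanish for $u\le0$. For $\ka>\frac12$ the sum is nonnegative by lemma \ref{ineq}. For $\ka\le\frac12$ and $\sigma(x)=-$ the sum is
\[
Bu^{-\ka}\int_{[0,u-1]}\big((y+1)^{\ka-1}-u^{\ka-1}\big)\,dC(y)\ge0 .
\]
For $\ka\le\frac12$ and $\sigma(x)=+$ it is at least $u^{-\ka}(A-BY_H(v))$, which is nonnegative by lemma \ref{limit}.

\medskip\noindent\emph{Step 3: the correlations.}
For $d\subset[\eps,1]$ let $\rho(d)=\int_{e\subset[\eps,\infty)}q(d\cup e)$. This is a bounded function. We claim that
\begin{equation}\label{rho}
\rho(d)=\eps^{-\ka}\big(1+O(e^{-\delta/2\eps})\big)\qquad\text{if }T(d)\le s+\delta/2 .
\end{equation}
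Inverting \eqref{q} gives $R(x)=\int_{e\subset(\min x,\infty)}q(x\cup e)$. Let $d$ be nonempty, with minimum $r$. Separating according to the smallest element of $d\cup e$, we get
\[
\rho(d)=R(d)+\int_\eps^rR(d\cup\{t\})\,d\mu(t).
\]

Here $u=u(d)\ge\delta/2>\eps$, so the Dirac term of $R_U(d)$ vanishes. The Dirac term of $R_U(d\cup\{t\})$ is present exactly when $\sigma(d)=\sigma_0$. Where $b=b(t,r)$ is positive, it increases with $t$ and satisfies $A_0b^{-\ka}\,db=\theta c\,t^{-\ka}dt$. Also $b(r,r)=ar$ and $b(\eps,r)\le a\eps<u$. Hence this term contributes
\[
\theta c\int_\eps^rt^{-\ka}\delta_0(u-b(t,r))\,dt=A_0u^{-\ka}\one_{u\le ar}=J(u;\eps,r),
\]
which is exactly the defect. By \eqref{buch}, $\rho(d)$ is the average over $U$ of $\phi^{\sigma(d)}(u(d),\eps)$.

The same holds for $d=\emptyset$, by \eqref{buch} with $t_2=1$; there is no defect, since $U>1\ge a$. Now \eqref{rho} follows from $F^\pm(s)=1+O(e^{-s})$.

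\medskip\noindent\emph{Step 4: back to primes.}
Let $\Lambda$ be an optimal polynomial in proposition \ref{dual}. For $n\mid P(z)$ put $\Lambda(n)=\sum_{d\mid n}\lambda_d$ and $h(n)=\prod_{p\mid n}g(p)/(1-g(p))$. Then
\begin{equation}\label{main}
\frac1{V(z)}\sum_d\lambda_dg(d)=\sum_{n\mid P(z)}\Lambda(n)h(n).
\end{equation}
We have $\sum_n|\Lambda(n)|h(n)=O(1)$. For the maximum this is theorem \ref{RI}. For the minimum it holds because \eqref{main} is nonnegative, while $\Lambda(1)\le1$ and all other values of $\Lambda$ are at most $0$.

Let $\sum'$ denote a sum over integers with no prime factor below $z^\eps$. M\"obius inversion gives
\begin{equation}\label{norm}
{\sum_d}'|\lambda_d|g(d)\le\prod_{z^\eps\le p<z}(1+g(p))\ {\sum_n}'|\Lambda(n)|g(n)=O(\eps^{-\ka}).
\end{equation}

To the primes $z^\eps\le p<z$, in decreasing order, assign adjacent intervals $I_p$ descending from $1$, with $\mu(I_p)=g(p)$. They fill an interval $[\eps_z,1]$ with $\eps_z\to\eps$. Each $I_p$ lies within $o(1)$ of the size of $p$, uniformly in $p$.

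Carry out step 1 with $\eps_z$ in place of $\eps$, and consider the measure with density $\eps_z^\ka q$. Let $n_p=|x\cap I_p|$ and $X_p=\min(n_p,1)$, and put $X_p=0$ for $p<z^\eps$. All bits vanish only for $x=\emptyset$.

Let $d\le z^s$ be composed of primes in $[z^\eps,z)$, so that it has at most $s/\eps$ prime factors. The integral of $\prod_{p\mid d}n_p$ is the integral of $\eps_z^\ka\rho$ over $\prod_{p\mid d}I_p$. Moreover,
\[
0\le\prod_{p\mid d}n_p-X_d\le\sum_{p'\mid d}(n_{p'}-1)\prod_{p\mid d}n_p .
\]
As $\rho$ is bounded, the right side has integral $O_{\eps,\delta}(g(d)\sum_{p\mid d}g(p))=o(g(d))$. So by \eqref{rho}, $X_d$ has integral $g(d)(1+O(e^{-\delta/2\eps})+o(1))$.

For the maximum, integrate the inequality $\one_0\le\Lambda$, use \eqref{norm}, and divide by $V(z)/V(z^\eps)\sim\eps^\ka$. This gives
\[
q(\emptyset)\le{\sum_n}'\Lambda(n)h(n)+O(\eps^{-2\ka}e^{-\delta/2\eps})+o(1).
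\]
The sum is at most $M(z,s)/V(z)$, because the terms omitted from \eqref{main} are nonnegative. For the minimum both inequalities are reversed. Now let $z\to\infty$, then $\eps\to0$, then $\delta\to0$. Since $q(\emptyset)\to F^\sigma(s)$, this and theorem \ref{RI} complete the proof.
\end{proof}

\subsection{An obstruction to optimality}\label{nonopt_sec}

An inequality like the first one in lemma \ref{ineq} turns out to be necessary for optimality.

\begin{proposition}\label{obs}
Let $\ka>\frac12$, and suppose that for some $v>0$,
\begin{equation}\label{crit}
(v+\alpha)^{-\ka}Y_C(v)<\frac2\beta\cdot\frac{C(v)}{v+1}.
\end{equation}
Then for every $s\ge\beta$,
\[
\limsup_{z\to\infty}\frac{M(z,s)}{V(z)}<F(s),\qquad\liminf_{z\to\infty}\frac{m(z,s)}{V(z)}>f(s).
\]
Moreover, $\beta^*<\beta$.
\end{proposition}

\begin{proof}
Suppose that one of the two inequalities fails. Then there are a sign $\sigma$ and distributions $\Q\in\A(z,s)$, along a sequence $z\to\infty$, with $\Q(\text{all bits are }0)/V(z)\to F^\sigma(s)$.

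We identify a set of primes with the set of their sizes. As before, $\sigma(d)=(-1)^{|d|}\sigma$ and $u(d)=s-T(d)$. Say that $d$ \emph{occurs} if its bits are $1$ and the bits of all primes below $\min d$ are $0$.

\medskip\noindent\emph{Step 1: rigidity.}
List the elements of a set in decreasing order. Call $d$ a \emph{node} if each of its nonempty proper initial segments $d'$ of type $-$ has $u(d')>\beta\min d'$. Call a nonempty node \emph{terminal} if it has type $-$ and $u(d)\le\beta\min d$. Put $\min\emptyset=1$. A node of type $+$ always has $u(d)>\alpha\min d$. We claim that for fixed $\eps>0$,
\begin{equation}\label{rigid}
\sum_{\text{nodes }d,\ \min d\ge\eps}\Big|\frac{\Q(d\text{ occurs})}{V(z)}-g(d)\phi^{\sigma(d)}(u(d),\min d)\Big|\to0 .
\end{equation}

For $\eps\le t\le\min d$, let $S(d,t)$ be the probability that the bits of $d$ are $1$ and all bits of size less than $t$ are $0$. Put
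\[
\Delta(d,t)=\sigma(d)\Big(g(d)\phi^{\sigma(d)}(u(d),t)-\frac{S(d,t)}{V(z)}\Big).
\]
A terminal node has $\Delta(d,\min d)\ge0$. For any other node, theorem \ref{RI} applied to $\Q$ conditioned on the bits of $d$ gives $\Delta(d,t)\ge-o(g(d))$, uniformly. For such a node the defect in \eqref{buch} vanishes. Comparing \eqref{buch} with the decomposition of $S(d,\eps)$ by the smallest nonzero bit, we get
\[
\Delta(d,\min d)=\Delta(d,\eps)+\sum_{\eps\le t<\min d}\Delta(d\cup\{t\},t)+o(g(d)),
\]
where $t$ runs over sizes of primes.

By induction on $j$, the sum of $\Delta(d,\min d)$ over the nodes in \eqref{rigid} with $|d|=j$ is at most $\Delta(\emptyset,1)+o(1)=o(1)$. Both $j$ and $\sum g(d)$ are bounded in terms of $\eps$ and $s$. This proves \eqref{rigid}.

\medskip\noindent\emph{Step 2: clusters.}
Let $L=v+2$. Fix an integer $k$ with $(-1)^k\sigma=+$, large in terms of $L$, $\beta$ and $s$. Take $\eps=s/(k+L+\alpha)$, and from now on measure sizes and levels in units of $\eps$. The total level is then $k+L+\alpha$.

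We will choose $\eta<\frac12$, then $\gamma<\eta$, then $\delta$, each small in terms of the earlier ones. Put $\zeta=(2k+\beta)\delta$, and assume $2\zeta<\gamma$. The implied constants below do not depend on $\delta$ or $z$.

A \emph{cluster prime} is one with size in $[1,1+\delta]$. Consider the sets $y\cup e$, where $y$ consists of between $1$ and $2k$ cluster primes, $e\subset[1+\gamma,L]$, and $T(e)\le2L+3$. Define the \emph{excess} of such a set by
\[
\xi=T(e)+|y|-k-L,\qquad\text{so that}\qquad\alpha-\xi-2k\delta\le u(y\cup e)\le\alpha-\xi .
\]
As $k$ is large, every initial segment inside $e$ has remaining level above $\beta L$. It follows that:
\begin{itemize}
\item a set of type $+$ is a node if $\xi<-\zeta$;
\item a set of type $-$ is a node if $\xi<1-\zeta$, and is terminal if also $\xi\ge-1$.
\end{itemize}

Let $\cN$ consist of the sets of type $-$ for which either $-1\le\xi<1-\zeta$, or else $-1-\zeta\le\xi<-1$, $|y|\ge k-1$ and $e\ne\emptyset$. On sets of the first kind $\phi^-$ vanishes. On sets of the second kind $\phi^-=O(\zeta)$, because $f(\beta+)=0$, and these sets have total $g$-weight $O(\delta^{k-1}\zeta)+o(1)$. Let $Z$ be the number of members of $\cN$ that occur. By \eqref{rigid},
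\begin{equation}\label{EZ}
\E_\Q Z\le\big(O(\delta^{k+1})+o(1)\big)V(z).
\end{equation}

Call $e$ \emph{bad} if $L-\zeta\le T(e)\le2L+3$, and $T(e)-L$ is at distance more than $\zeta$ from every positive integer of the same parity as $|e|$. For a bad $e$ there is an integer $0\le i\le L+4$, of parity opposite to $|e|$, such that $y\cup e\in\cN$ whenever $|y|=k-i$. Indeed, take the nonnegative integer of that parity nearest to $T(e)-L$.

\medskip\noindent\emph{Step 3: a pointwise inequality.}
Given the bits, let $x$ be the set of primes with bit $1$ and size in $[1+\gamma,L]$. Define
\begin{align*}
W_1&=\sum_{\substack{\pi\subset x,\ |\pi|=2\\ T(\pi)\le2+\eta}}\ \ \sum_{\substack{\pi\subset e\subset x\\ T(e)<L-\zeta}}(-1)^{|e|},\\
W_2&=\sum_{\substack{e\subset x,\ |e|\text{ odd}\\ L-1-\eta+\gamma\le T(e)\le L-1}}\Big(1-\#\{t\in x\setminus e:\ T(e)+t<L-\zeta\}\Big).
\end{align*}
Let $W$ be $W_1+W_2$ times the number of $k$-sets $y$ of cluster primes that occur. Then $W$ is a linear combination, with bounded coefficients, of the indicators that sets $y\cup e$ occur. These sets have $|y|=k$, $e\ne\emptyset$ and $\xi<-\zeta$, so they are nodes. We claim that
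\begin{equation}\label{point}
W\ge-O(Z).
\end{equation}
We may assume that some $y$ occurs.

Suppose first that at least $2k$ cluster primes have bit $1$. Given a term $y\cup e$ that occurs, add such primes to $y$ one at a time, until the type is $-$ and $\xi\ge-1-\zeta$. The resulting set occurs and lies in $\cN$. It has a bounded number of subsets, so $|W|=O(Z)$.

Otherwise the number of sets $y$ is bounded. Distinct bad subsets of $x$ give distinct members of $\cN$ that occur. So it suffices to show that $W_1+W_2\ge-O(\text{number of bad subsets of }x)$. Call an element of $x$ \emph{small} if it is at most $1+\eta$. If there are no small elements, then $W_1=0$ and $W_2\ge0$. If there are, we have three cases.
\begin{enumerate}
\item $T(x)<L-\zeta$. Each inner sum in $W_1$ is complete, so it equals $0$ or $1$. In each term of $W_2$ we have $T(x\setminus e)<2$, so $|x\setminus e|\le1$. Thus $W_1,W_2\ge0$.

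\item $L-\zeta\le T(x)<L+\frac32$. Here $W_1+W_2=O(1)$, which suffices if $x$ is bad. If it is not, then $|x|$ is odd and $|T(x)-L-1|\le\zeta$. Every proper subset of $x$ has sum less than $L-\zeta$. So each inner sum in $W_1$ lacks only the term $e=x$, and $W_1$ is the number of pairs $\pi$. In each term of $W_2$, the set $x\setminus e$ is one of these pairs, and the term is at least $-1$. Thus $W_1+W_2\ge0$.

\item $T(x)\ge L+\frac32$. Extend each $e\subset x$ with $T(e)<L$ to a set $e_1\subset x$ with $L+\frac32\le T(e_1)\le2L+\frac32$. Form $e_2$ by adding a small element $t$ to $e_1$ if this is possible, and by removing a small element $t$ if it is not. One of $e_1,e_2$ is bad, since otherwise $t$ would be within $2\zeta$ of an odd integer. A removal happens only if $x$ has at most $2L+2$ small elements. So each bad set arises from a bounded number of sets $e$, and the required bound follows.
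\end{enumerate}
This proves \eqref{point}.

\medskip\noindent\emph{Step 4: the expectation.}
By \eqref{rigid}, $\E_\Q W/V(z)$ converges as $z\to\infty$. As $\delta\to0$, its limit is
\[
\eps^{-\ka}\,\frac{(\ka\delta)^k}{k!}\,\big(w(\eta,\gamma)+o(1)\big).
\]
Here $w(\eta,\gamma)$ is obtained from $W_1+W_2$ by setting $\zeta=0$ and integrating each term $e$ against $F^{\pm}(L+\alpha-T(e))$, with the sign $(-1)^{|e|}$. These functions are bounded, and they vanish for $T(e)\ge L$. So as $\gamma\to0$, $w(\eta,\gamma)$ tends to
\[
\int_{\substack{\pi\subset(1,\infty),\ |\pi|=2\\T(\pi)\le2+\eta}}\!N^+(L+\alpha-T(\pi))
+\int_0^\eta H'(L-1-r)\Big(f(\beta+r)-\int_1^{1+r}\!F(\beta+r-t)\,d\mu(t)\Big)dr .
\]

Now let $\eta\to0$. The pairs $\pi$ have measure asymptotic to $\ka^2\eta^2/4$. The expression in large parentheses is asymptotic to
\[
\ka A\alpha^{-\ka}\Big(\frac1\beta-1\Big)r=-\frac{\ka c\,r}{\beta},
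\]
and $H'(L-1)=\ka C(v)/(v+1)$. By lemma \ref{alt}, the total is
\[
\frac{c\ka^2\eta^2}4\Big((v+\alpha)^{-\ka}Y_C(v)-\frac2\beta\cdot\frac{C(v)}{v+1}+o(1)\Big).
\]
By \eqref{crit} we can fix $\eta$ and $\gamma$ with $w(\eta,\gamma)<0$. Then $\lim\E_\Q W/V(z)$ is negative and of order $\delta^k$. For small $\delta$ this contradicts \eqref{EZ} and \eqref{point}. The two inequalities of the proposition follow.

Finally, let $s<\beta$ be close to $\beta$, and let $\Q\in\A(z,s)$. By what we have just proved at level $\beta$, the bits below $z^{s/\beta}$ all vanish with probability at least $c_0V(z)$ for large $z$, where $c_0>0$ does not depend on $s$. Condition in turn on each remaining bit being $1$, and apply the upper bound of theorem \ref{RI} to the bits below $z^{\alpha/(2\beta)}$. This shows that the remaining bits reduce the probability by at most $(O(\beta-s)+o(1))V(z)$. Hence $\beta^*<\beta$.
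\end{proof}

Two cases serve as checks. For $\ka=1$ we have $\alpha=1$, and the two sides of \eqref{crit} are equal for every $v$. Letting $v\to0$ shows that \eqref{crit} holds whenever $\beta>2$. This recovers the known failure of optimality for $\ka>1$.

\subsection{Dimensions close to $1$}

Below dimension $1$ we use large values of $v$ instead.

\begin{theorem}\label{nonopt}
Let $\frac12<\ka<1$, and suppose that $\beta<4-2/\ka$. Then for every $g$ of dimension $\ka$ we have $\beta^*<\beta$, and for every $s\ge\beta$,
\[
\limsup_{z\to\infty}\frac{M(z,s)}{V(z)}<F(s),\qquad\liminf_{z\to\infty}\frac{m(z,s)}{V(z)}>f(s).
\]
There is a $\ka_1<1$ such that the hypothesis holds for all $\ka_1<\ka<1$.
\end{theorem}
\begin{proof}
By lemma \ref{growth}, $\tilde G$ and $Y_{\tilde G}$ are bounded, while $v^{\ka-1}G(v)\to\infty$. Since $2C=G+\tilde G$, lemma \ref{limit} gives
\[
\lim_{v\to\infty}\frac{(v+1)(v+\alpha)^{-\ka}Y_C(v)}{C(v)}=\theta .
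\]
The hypothesis says that $\theta<2/\beta$, so proposition \ref{obs} applies.

For the last assertion we must show that $\psi(s)>0$ at $s=3-2/\ka$. Put $j(y)=(1-e^{-y})/y$. Integration by parts in \eqref{psi} gives
\[
(2\ka-1)\psi(s)=(s-\ka)\int_0^\infty h_s(y)y^{1-2\ka}dy+\ka\int_0^\infty(1-j(y))h_s(y)y^{1-2\ka}dy .
\]
As $\ka\uparrow1$, we have $s-\ka\sim-(1-\ka)$, and the first integral is asymptotic to $1/(2-2\ka)$. So the first term tends to $-\frac12$.

The second term tends to its value at $s=\ka=1$, by dominated convergence. At that point $h_s(y)\ge e^{-y^2/4}$. Also $1-j(y)\ge y/(y+2)$, which is equivalent to $\tanh(y/2)\le y/2$. By Jensen's inequality, the limit of the second term is at least
\[
\int_0^\infty\frac{e^{-y^2/4}}{y+2}\,dy\ge\frac{\sqrt\pi}{2+2/\sqrt\pi}>0.56 .
\]
So $\psi(s)>0$ for $\ka$ close to $1$.
\end{proof}

\section{Open questions}
\begin{enumerate}
\item For $\frac12<\ka<1$, is Rosser's sieve optimal exactly when $\beta\ge4-2/\ka$?
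\item What is the left derivative of $\beta^*$ at $\ka=1$?
\item Is there a sequence of arithmetic interest which attains the bounds of theorem \ref{opt} for some $\ka\ne\frac12$?
\end{enumerate}

\section{Appendix}

\subsection{The functions $C$ and $H$}

\begin{proof}[Proof of lemma \ref{growth}]
By \eqref{CH}, $v\tilde G'(v)=-\ka\tilde G(v-1)$. Hence
\[
v\tilde G(v)=(1-\ka)\int_0^v\tilde G+\ka\int_{v-1}^v\tilde G .
\]
So $\tilde G$ cannot have a first zero. It is therefore positive and nonincreasing, and $H\le C$.

The upper bound for $G'/G$ follows from $vG'(v)=\ka G(v-1)$. For $v>1$ we have $\int_{\max(1,v-1)}^vd\mu\le\omega/v$. Integrating \eqref{CH} over this interval gives
\[
G(v)\le\Big(1+\frac\omega v\Big)G(v-1),\qquad H(v)\le H(v-1)+\frac\omega vC(v-1)\le\Big(1+\frac\omega v\Big)C(v-1).
\]
Substituting these into \eqref{CH} gives the two lower bounds.
\end{proof}

\subsection{The inequalities for $1/2<\ka\le2/3$}

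\begin{proof}[Proof of lemma \ref{ineq}]
In this range $\theta\ge2$ and $\omega<0.925$. Throughout, $u=v+\alpha$.

\medskip\noindent\emph{The inequality for $H$.}
The function $\theta u^\ka H(v)/(u+1)-Y_H(v)$ vanishes on $[0,1]$. Since $\theta(1-\ka)=\ka(\theta-1)$, its derivative for $v>1$ is
\[
\frac{u^{\ka-1}}{u+1}\Big[\big((\theta-1)u-1\big)H'(v)-\big((\theta-1)u-\theta\big)\frac{\ka H(v)}{u+1}\Big].
\]
This is nonnegative, because $(\theta-1)u\ge1$ and, by lemma \ref{growth}, $H'\ge\ka H/(u+1)$.

\medskip\noindent\emph{A lower bound for $Y_G$.}
Let $w(v)=u^{\ka-1/2}(v+\omega)^{-1/2}$. For $v>1$ we have $\theta w\ge u^{\ka-1}$. Using lemma \ref{growth} and $\theta(\ka-\frac12)=\frac\ka2$, we get
\begin{align*}
\frac{(\theta wG-Y_G)'}G&\ge\frac{\ka(\theta w-u^{\ka-1})}{v+\omega}+\theta w'\\
&=\frac{\ka w}2\Big(\frac1u+\frac1{v+\omega}\Big)-\frac{\ka u^{\ka-1}}{v+\omega}\ \ge\ 0,
\end{align*}
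by the inequality of arithmetic and geometric means. Also $w=u^{\ka-1}(1+O(1/u))$, so $\theta wG-Y_G\to0$ by lemmas \ref{growth} and \ref{limit}. Therefore
\begin{equation}\label{YG}
Y_G(v)\ge\theta w(v)G(v)\qquad(v\ge1).
\end{equation}

\medskip\noindent\emph{Bounds on $\alpha$.}
Put $K=\theta\alpha^{1-\ka}$ and $\ell_0=1-\alpha\theta$. Taking $v=1$ in \eqref{YG} gives
\begin{equation}\label{K}
K\le\sqrt{1+\omega}\;\beta^{1/2-\ka}<1.388 .
\end{equation}
We claim that
\begin{equation}\label{num}
\ell_0>0,\qquad2\ell_0+\alpha\ge\omega,\qquad Ku^\ka-u\le\ell_0\quad\text{for all }u>0 .
\end{equation}
Since $\ka K<1$, it is enough to check the last inequality for $u\le1$.

If $\alpha\theta\le0.51$, the first two inequalities are clear, and $Ku^\ka-u\le K\sqrt u-u\le K^2/4<0.49$.

Suppose that $\alpha\theta>0.51$. With $\nu=\ka/(1-\ka)\in(1,2]$ we have
\[
\alpha\theta=K^{1+\nu}(1-1/\nu)^\nu,
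\]
and the last factor increases with $\nu$. If $\ka\le\frac58$, then \eqref{K} gives $K<1.367$, so $\alpha\theta<1.367^{8/3}(2/5)^{5/3}<0.51$. Hence $\ka>\frac58$, which gives $\theta<\frac52$ and $\alpha>\frac15$.

The function $\sqrt{1+2\ka\log2}\,(6/5)^{1/2-\ka}$ increases on our range of $\ka$, so now \eqref{K} gives $K<1.346$. Consequently $\alpha\theta\le1.346^3/4<0.61$. So $\ell_0>0.39$ and $2\ell_0+\alpha>0.98$. For $u\le1$,
\[
Ku^\ka-u\le Ku^{5/8}-u\le\tfrac38\big(\tfrac58\big)^{5/3}K^{8/3}<0.38 .
\]
This proves \eqref{num}.

\medskip\noindent\emph{The inequality for $C$.}
As $2C=G+\tilde G$, it suffices to prove
\[
Y_\Gamma(v)\ge\frac{\theta u^\ka}{u+\ell_0}\,\Gamma(v)\qquad\text{for }\Gamma=G\text{ and }\Gamma=\tilde G .
\]
The last part of \eqref{num} says that $\theta u^\ka/(u+\ell_0)\le\alpha^{\ka-1}$. Since $d\tilde G\le0$ on $(0,\infty)$, we have $Y_{\tilde G}(v)\ge\alpha^{\ka-1}\tilde G(v)$. As $\tilde G>0$, this settles the case $\Gamma=\tilde G$. It also settles $\Gamma=G$ for $v\le1$, where the two functions agree.

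For $\Gamma=G$ and $v\ge1$, the middle part of \eqref{num} gives $(u+\ell_0)^2\ge u(u+2\ell_0)\ge u(v+\omega)$. Hence $w(v)\ge u^\ka/(u+\ell_0)$, and \eqref{YG} finishes the proof.
\end{proof}

\end{document}
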